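# TRAPPING WITHOUT RESONANCES IN LOGARITHMIC REGIONS FOR METRICS ON EUCLIDEAN SPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Vainberg, a smooth nontrapping perturbation of the Laplacian has finitely many resonances in each logarithmic neighborhood of the real axis. We show that the converse is false. In every odd dimension $n\ge5$ we construct a smooth metric on $\mathbb R^n$, Euclidean outside a compact set, whose trapped set has positive entropy and contains infinitely many closed geodesics, but which has only finitely many resonances in $\{\operatorname{Im}\lambda\ge-|\lambda|^\alpha\}$ for each $\alpha<1/2$. Its wave trace is therefore smooth away from the origin. As a further application, we obtain closed manifolds on which the wave trace is smooth at the length of a closed geodesic, so that the Poisson relation is a strict inclusion.

## 1. INTRODUCTION

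### 1.1. Results.

Let $n$ be odd and let $g$ be a smooth metric on $\mathbb R^n$ which is Euclidean outside a compact set. The resolvent $(-\Delta_g-\lambda^2)^{-1}$ continues meromorphically from $\operatorname{Im}\lambda>0$ to $\mathbb C$, and its poles are the resonances; see [10]. We write $\mathcal R_g$ for the set of resonances, counted with multiplicity. The trapped set $K_g$ consists of the unit covectors whose geodesics are bounded for all time.

Vainberg's theorem ([25], [10, Section 4.6]) says that if $K_g=\emptyset$, then
$$\#\{\lambda\in\mathcal R_g:\operatorname{Im}\lambda\ge-M\log(1+|\lambda|)\}<\infty\quad\text{for every }M>0.\tag{1.1}$$
In the other direction, many mechanisms that keep singularities of waves in a bounded region are known to violate (1.1). They include jumps of a potential [8], cone points [12], and periodic rays which make the wave trace singular [2], [22].

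It is thus natural to ask whether (1.1) characterizes nontrapping. This is a weak form of a question going back to Lax and Phillips [18], who conjectured that trapping produces resonances converging to the real axis. Ikawa disproved that conjecture [13], and proposed instead that trapping produces infinitely many resonances in some strip [14].

We show that trapping need not produce resonances in any logarithmic region, nor in much larger regions.

**Theorem 1.1.** *Let $n\ge5$ be odd. There are a smooth metric $g$ on $\mathbb R^n$, Euclidean outside a compact set, and a number $L>0$ with the following properties.*

*i) The set $K_g$ has two parts, exchanged by time reversal. On each, the geodesic flow is the suspension of the full shift on two symbols with return time $L$. In particular, there are closed geodesics of length $NL$ for every $N\ge1$.*

*ii) For every $\alpha<1/2$,*
$$\#\{\lambda\in\mathcal R_g:\operatorname{Im}\lambda\ge-|\lambda|^\alpha\}<\infty.\tag{1.2}$$

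The region in (1.2) is larger than the resonance-free region of a spherical obstacle, whose exponent is $1/3$.

We next turn to the regularized wave trace
$$\Theta_g(t)=\operatorname{tr}\left(\cos t\sqrt{-\Delta_g}-\cos t\sqrt{-\Delta}\right).$$
Its nonzero singularities can occur only at lengths of closed geodesics. For our metric none of these lengths is detected.

**Theorem 1.2.** *For the metric of Theorem 1.1, $\Theta_g\in C^\infty(\mathbb R\setminus\{0\})$.*

On a closed manifold, the Poisson relation [9] says that the positive singular support of $\operatorname{tr}\cos t\sqrt{-\Delta}$ is contained in the length spectrum. Equality holds generically. To our knowledge, it was not known whether equality can fail for the scalar Laplacian.

**Theorem 1.3.** *Let $n\ge5$ be odd and let $N\ge1$. There is a smooth metric on the torus $\mathbb T^n$ which has closed geodesics of lengths $L,2L,\dots,NL$, and whose wave trace is smooth on $(0,NL+1)$.*

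The idea of the construction is as follows. On each circuit, a trapped geodesic passes through one of two arms of equal length. Both arms are invariant under translation in two variables $(x,y)$, so waves can be decomposed according to the dual frequency $\theta$. At $\theta=0$ the arms transmit waves with opposite signs, to all orders in $1/\lambda$. A circuit therefore multiplies a wave by $O(|\theta|)$.

Each circuit also contracts one component of $\theta$ and expands the other. During $N\gg\log|\lambda|$ circuits, a wave which does not escape spends a fixed proportion of its time at $|\theta|\le e^{-cN}$. It loses a factor $e^{-cN^2}$, which is incompatible with the decay rate of a resonant state.

Our construction does not cover $n=3$, Euclidean obstacles, or pure potential scattering. We do not know whether the exponent $1/2$ can be improved.

### 1.2. Relation to existing work.

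Cunningham [8] relates resonances in logarithmic regions to the growth of the scattering determinant along logarithmic curves. His description of the strings of resonances of singular potentials assumes that contributions of equal length and strength do not sum to zero [8, Definition 1.5(iii)]. Our starting point is this excluded case. We arrange such a cancellation for all closed geodesics at once, and to infinite order.

Ikawa's conjecture is known for several small convex bodies [23], and for analytic strictly convex bodies satisfying the no-eclipse condition [6]. Theorem 1.1 shows in particular that its analogue for metrics fails even when strips are replaced by arbitrary logarithmic regions. By contrast, trapping is always detected by the size of the resolvent on the real axis [4].

Related cancellations appear elsewhere. Interference between homoclinic trajectories is studied in [5]. Nilpotency underlies Christiansen's complex potentials without resonances [7], and occurs in the Walsh models of [20]. Jézéquel [15] constructs weighted horseshoes without Ruelle resonances. Koval and Vig [17] obtain cancellations of any finite order in the wave trace of convex planar domains.

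We also borrow several devices. Realizing a linear hyperbolic map inside a geodesic flow is as in [3]. Using a weakly convex function to select the bounded geodesics is in the spirit of [1]. The reduction to a transfer operator follows [11], [19]. The sign comes from the classical antiperiodicity of waves on the round sphere.

## 2. WAVE FRONT SETS IN GEVREY CLASSES

We will iterate a transfer operator a large number of times, so errors of size $O(|\lambda|^{-\infty})$ are too big. This section collects the sharper tools we need, and proves the identity which supplies the sign.

### 2.1. Preliminaries.

Let $\mathcal G^\sigma$ be the class of smooth functions satisfying $|\partial^\beta f|\le C^{|\beta|+1}\beta!^\sigma$ on compact sets, and put $\mathcal G=\bigcap_{\sigma>1}\mathcal G^\sigma$. This class is closed under products, composition and inversion. It contains cutoff functions by the Denjoy–Carleman theorem. *All cutoffs, metrics and changes of coordinates below belong to $\mathcal G$.*

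Fix $0<\alpha<1/2$ and $1<\sigma<2$ with $2\alpha<1/\sigma$. We consider sequences indexed by $h=h_j\to0$.

**Definition 2.1.** A sequence of numbers is *moderate* if it is $O(\exp h^{-\alpha_1})$ for some $\alpha_1<1/\sigma$. It is *negligible* if it is $O(\exp(-ch^{-1/\sigma}))$ for some $c>0$. For functions and operators these terms refer to norms. A sequence of distributions is moderate if it is so locally in some Sobolev space.

For moderate $u$, we say $(X_0,\Xi_0)\notin\operatorname{WF}(u)$ if, for some cutoff $\chi$ with $\chi(X_0)\ne0$, the sequence $\widehat{\chi u}(\Xi/h)$ is negligible uniformly for $\Xi$ near $\Xi_0$. We say that $u=v$ *at* a point, or *along* a curve, if $\operatorname{WF}(u-v)$ misses that point or curve.

The usual properties follow from $|\hat\chi(\Xi)|\le Ce^{-c|\Xi|^{1/\sigma}}$; see [21]. The set $\operatorname{WF}(u)$ is closed and invariantly defined, and differential operators do not enlarge it. If $a$ is a cutoff in some of the phase space variables and $\operatorname{Op}(a)=a(X,hD)$, then:

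- $\operatorname{WF}(\operatorname{Op}(a)u)\subset\operatorname{WF}(u)\cap\operatorname{supp}a$, and $\operatorname{Op}(a)u=u$ at interior points of $\{a=1\}$.
- Up to a negligible operator, $\operatorname{Op}(a)$ moves supports by at most a unit distance.
- If $u$ is moderate in $L^2$, and $\operatorname{supp}a$ is compact and disjoint from $\operatorname{WF}(u)$, then $\operatorname{Op}(a)u$ is negligible in $L^2$.

**Proposition 2.2.** *Let $P$ be a second order operator with coefficients in $\mathcal G$ and principal symbol $|\Xi|_g^2$. Put $Q=\partial_t^2+P$, and let $\tau$ be dual to $t$.*

*i) Let $U(t,X)$ be moderate. In $\{\tau\ne0\}$, the set $\operatorname{WF}(U)\setminus\operatorname{WF}(QU)$ lies in $\{\tau^2=|\Xi|_g^2\}$. A bicharacteristic segment along which $QU=0$ is either contained in $\operatorname{WF}(U)$ or disjoint from it.*

*ii) Let $u(X)$ be moderate, and suppose*
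$$h\operatorname{Re}\mu\to\mu_0>0,\qquad\operatorname{Im}\mu=O(h^{-\alpha}).\tag{2.1}$$
*Then the same statements hold for $u$ and $P-\mu^2$, with the geodesic flow on $\{|\Xi|_g=\mu_0\}$. If $(P-\mu^2)u$ vanishes identically and $\operatorname{WF}(u)=\emptyset$, then a subsequence of $u$ is negligible in $L^2_{\rm loc}$.*

*Proof.* For a single distribution and the usual $\mathcal G^\sigma$ wave front set, i) is microlocal ellipticity together with the propagation theorem for strictly hyperbolic operators with Gevrey coefficients; see [21], [24], [16]. We reduce to that case.

Suppose i) fails at a point or on a compact segment, where $\tau=\tau_0$. It then fails for a subsequence with $h_{j+1}\le h_j/4$. Replace $U_j$ by $\chi(h_jD_t)(\chi'(t)U_j)$. Here $\chi$ is a narrow cutoff equal to one near $\tau_0$, and $\chi'=1$ near the relevant times. Since $Q$ commutes with $\chi(h_jD_t)$, neither wave front set changes near the segment. Now form
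$$\sum_j\exp(-h_j^{-\alpha_2})U_j,\qquad\alpha_1<\alpha_2<1/\sigma.$$
The terms have well separated time frequencies, and the weights do not affect negligibility. So near the segment, the $\mathcal G^\sigma$ wave front set of the sum is the cone over that of the sequence. The same holds after applying $Q$. This contradicts the classical theorem.

For ii), take $U=e^{-i\mu t}u$. In the last assertion, the weighted sum of the $e^{-i\mu_jt}u_j$ solves the wave equation and has empty wave front set. It therefore belongs to $\mathcal G^\sigma$. Testing it against $e^{it\operatorname{Re}\mu_j}$ times a cutoff shows that $u_j$ is negligible. ∎

### 2.2. Outgoing solutions.

From now on
$$\lambda=h^{-1}-i\nu,\qquad0\le\nu\le2h^{-\alpha}.\tag{2.2}$$
Let $P$ be the nonnegative Laplacian of a metric on $\mathbb R^n$ uniformly equivalent to the Euclidean one, and let $\Phi^t$ be its geodesic flow. Given $T$, choose a cutoff $\chi_T$ equal to one near $[0,T]$ and vanishing for $t\ge T+1$. Set
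$$Ev=\int_0^\infty\chi_T(t)e^{i\lambda t}S(t)v\,dt,\qquad S(t)=\frac{\sin t\sqrt P}{\sqrt P}.\tag{2.3}$$
Then $\|E\|_{L^2\to H^1}\le Ce^{(T+1)\nu}$. By finite speed of propagation, $E$ moves supports by a bounded distance, and so it acts on $L^2_{\rm loc}$.

**Lemma 2.3.** *Let $v$ be moderate, and let $Y$ be the set of unit covectors in $\operatorname{WF}(v)$. Then*
$$\operatorname{WF}(Ev)\subset\operatorname{WF}(v)\cup\bigcup_{0\le t\le T+1}\Phi^tY,\qquad\operatorname{WF}\big((P-\lambda^2)Ev-v\big)\subset\bigcup_{T\le t\le T+1}\Phi^tY.$$

*Proof.* The function $V=1_{t>0}S(t)v$ satisfies $QV=\delta(t)\otimes v$ and vanishes for $t<0$. Suppose $(t,X,-1,\Xi)\in\operatorname{WF}(V)$. By Proposition 2.2, either $t=0$ and $(X,\Xi)\in\operatorname{WF}(v)$, or $t>0$ and $(X,\Xi)\in\Phi^tY$. Now use
$$Ev=\int e^{i\lambda t}\chi_TV\,dt,\qquad(P-\lambda^2)Ev-v=\int e^{i\lambda t}[Q,\chi_T]V\,dt.$$
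The factor $e^{\nu t}$ is analytic with moderate bounds, so only the frequency $\tau=-1$ contributes. ∎

**Lemma 2.4.** *Let $n\ge3$ be odd and let $g$ be Euclidean outside a compact set. Suppose there is a sequence of resonances satisfying (2.2). Then there is a moderate sequence of solutions of $(-\Delta_g-\lambda^2)u=0$ such that $W=\operatorname{WF}(u)$ is a closed, flow-invariant set of unit covectors. Every geodesic in $W$ is bounded in the past, and $W\cap K_g\ne\emptyset$.*

*Proof.* Let $\chi$ be a cutoff equal to one near the perturbation, supported inside a ball $B$. Take resonant states with $\|u\|_{L^2(B)}=1$. They satisfy
$$(1-\chi)u=R_0(\lambda)[\Delta,\chi]u,$$
where $R_0$ is the free resolvent [10, Section 4.2]. Elliptic estimates give $\|[\Delta,\chi]u\|\le C/h$.

By Huygens' principle, on any fixed ball $R_0(\lambda)$ agrees with the Euclidean operator (2.3) for large $T$. Hence $u$ is moderate. By Lemma 2.3, every point of $W$ outside $B$ lies on a ray leaving $B$.

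Proposition 2.2 shows that $W$ is nonempty, invariant, and consists of unit covectors. A geodesic unbounded in the past is eventually, in backward time, a Euclidean ray receding from $B$, so it cannot lie in $W$. Finally, any backward limit point of a geodesic in $W$ belongs to $W\cap K_g$. ∎

### 2.3. A turn around the sphere.

Let $\varphi$ solve
$$\varphi''-(\tan w)\varphi'=\tfrac14\varphi,\qquad\varphi(0)=1,\quad\varphi'(0)=0.$$
It is analytic and positive for $|w|<\pi/2$. For $k\in\{1,2\}$, give the strip $\mathbb R_s\times\{|w|<1/2\}$ the metric $\cos^2(kw)\,ds^2+dw^2$, and set
$$P^{(k)}u=-\varphi(kw)^{-2}\operatorname{div}\big(\varphi(kw)^2\nabla u\big),\qquad\mathcal Tu(s,w)=u(s-2\pi,w).$$
The strip covers an equatorial band of the sphere of radius $1/k$, on which $s$ has period $2\pi/k$. A geodesic close to the equator returns to the same values of $w$ and $\dot w$ after length $2\pi$, during which $s$ changes by $2\pi$.

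**Lemma 2.5.** *Let $\mu$ satisfy (2.1). Suppose $(P^{(k)}-\mu^2)u=0$ along an open geodesic arc $\gamma$ in the strip, on which $s$ increases. If $m\in\gamma$ and $\gamma$ extends a distance greater than $2\pi$ before $m$, then*
$$u=(-1)^ke^{2\pi i\mu}\,\mathcal Tu\quad\text{at }m.$$

*Proof.* The equation for $\varphi$ gives
$$\varphi(kw)\,P^{(k)}\varphi(kw)^{-1}=-\Delta+k^2/4.$$
On the sphere this operator has eigenvalues $k^2(j+\frac12)^2$. Let $Q$ be the corresponding wave operator. Every solution of $QV=0$ on the sphere, pulled back to the strip, satisfies
$$V(t,s,w)=(-1)^kV(t-2\pi,s-2\pi,w).\tag{2.4}$$

Put $U=e^{-i\mu t}\varphi(kw)u$. Let $\Gamma$ be the bicharacteristic over $\gamma$ which reaches $m$ at time $2\pi$. It is defined for $t\ge-3\varepsilon$ when $\varepsilon$ is small. Let $\vartheta(t)$ pass from $0$ to $1$ on $[-2\varepsilon,-\varepsilon]$. Let $\chi(s,w)$ be a cutoff with small support, equal to one near the part $|t|\le3\varepsilon$ of $\Gamma$.

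Solve $QV=\chi[Q,\vartheta]U$ on the sphere, with $V=0$ for $t<-2\varepsilon$, and pull $V$ back to the strip. Then $Q(V-\vartheta U)=0$ along $\Gamma$. By Proposition 2.2, $V=U$ along $\Gamma$ for $t>-\varepsilon$. Since (2.4) holds for $t$ near $2\pi$, the lemma follows. ∎

## 3. CONSTRUCTION OF THE METRIC

In this section we define $g$ and prove Theorem 1.1 i).

### 3.1. The two arms.

Let $I=[-2,2]$ and $c_\pm(x)=(x\pm3)/4$. The intervals $c_\pm(I)$ are disjoint and lie in the interior of $I$. Let $\mathcal C$ be the Cantor set with $\mathcal C=c_+(\mathcal C)\cup c_-(\mathcal C)$. The maps
$$f_\pm(x,y)=(c_\pm^{-1}(x),c_\pm(y)):\quad c_\pm(I)\times I\to I\times c_\pm(I)$$
form a linear horseshoe. Its invariant set is $\mathcal C^2$, where it is conjugate to the full shift on two symbols.

Set $L=30$, and choose functions of $s$ as follows.

- The function $k$ has values in $[1,2]$, with $k=1$ for $s\le9$ and $k=2$ for $s\ge10$.
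- For $s\le21$, put $k_+(s)=k(s)$ and $k_-(s)=k(s-2\pi)$. Continue both by one function with values in $[1,2]$, equal to $1$ for $s\ge29$.
- The function $d$ is positive, with $d=1$ for $s\le21$ and $d=4$ for $s\ge29$.
- The function $b\ge0$ is nonzero and supported in $(21,29)$.

With $r\in\mathbb R^{n-5}$, the arm with sign $\pm$ is the set
$$\{(s,x,y,w,r):0\le s\le L,\ x\in c_\pm(I),\ y\in I,\ |w|,|r|<1/2\},$$
with the metric
$$G_\pm=\cos^2(k_\pm w)\,ds^2+dw^2+d^2dx^2+d^{-2}\varphi(k_\pm w)^4dy^2+dr^2.\tag{3.1}$$

We place the arms in $(\mathbb R/L\mathbb Z)\times\mathbb R^{n-2}$, which we regard as an open subset of $S^{n-1}$. Let $d_2(s)$ decrease from $1$ to $1/4$ on $[1,2]$, and let $d_1(s)$ increase from $1$ to $4$ on $[3,4]$. Define
$$\iota_\pm(s,x,y,w,r)=\big(s,\ \pm1+d_1(s)(x\mp1),\ \pm1+d_2(s)(y\mp1),\ w,\ r\big).$$
The two images are separated by the $x$ coordinate for $0<s\le3$, and by the $y$ coordinate for $2\le s<L$. Near $s=0$ the map $\iota_\pm$ is the identity, and near $s=L$ it acts by $f_\pm$. On both sides of $s=0\bmod L$, each arm therefore induces the same metric
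$$\cos^2w\,ds^2+dw^2+dx^2+\varphi(w)^4dy^2+dr^2.$$

Let $K_0$ be the union of the curves $s\mapsto\iota_\pm(s,x,y,0,0)$ with $x\in c_\pm(\mathcal C)$ and $y\in\mathcal C$. It is the suspension of the horseshoe. Its flow lines are unit speed geodesics. Using a partition of unity, choose a metric $G$ on $S^{n-1}$ given by (3.1) near $K_0$.

There is a compact neighborhood $\mathcal N$ of $K_0$, on which (3.1) holds, such that every complete $G$-geodesic in $\mathcal N$ has $\dot s\ne0$. Otherwise, shrinking $\mathcal N$ would give a limiting geodesic in $K_0$ with $\dot s=0$ somewhere. This is impossible: since $\mathcal C^2$ is totally disconnected, a continuous curve in $K_0$ stays on one flow line.

### 3.2. Removing the other bounded geodesics.

Let $\varrho\ge0$ be a function on $S^{n-1}$ which vanishes near $K_0$ and is positive outside $\mathcal N$. Let $\tilde b\ge0$ be $b(s)$ times a cutoff equal to one on $\mathcal N$. Let $\psi_1(z)$ be nondecreasing and zero near $0$, with $\psi_1'>0$ for $|z|\ge1/2$. Put
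$$\psi=z\varrho+\tilde b\,z(z^2+w^2+|r|^2)+\psi_1(z),$$
so that
$$\partial_z\psi=\varrho+\tilde b\,(3z^2+w^2+|r|^2)+\psi_1'(z)\ge0.\tag{3.2}$$

We take $g=dz^2+g_z$, where $g_z=e^{2\psi}G$ for $|z|\le1$. To complete the definition, let $g_S$ be the round metric.

On $1\le z\le2$, pass from $e^{2\psi}G$ to $(z+z_2)^2g_S$ by convex combinations with monotone weights. Here $z_2$ is so large that the second metric dominates the first. On $-1-2\varepsilon\le z\le-1-\varepsilon$, pass in the same way from $(z+z_1)^2g_S$ to $e^{2\psi}G$. Here $z_1=1+3\varepsilon$, and $\varepsilon$ is so small that the second metric again dominates the first. Beyond these intervals use the round metrics.

Then $\partial_zg_z>0$ for $|z|\ge1/2$. Adding a point at $z=-z_1$ and reparametrizing the radius, we obtain a metric of class $\mathcal G$ on $\mathbb R^n$ which is Euclidean outside a compact set.

Write $q=(w,r,z)$. Near $K_0\times\{z=0\}$, in the coordinates of either arm,
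$$g=dz^2+\exp\big(2b(s)z|q|^2\big)\,G_\pm.\tag{3.3}$$
This metric is invariant under translation in $(x,y)$. For $s\le21$ it is also invariant under translation in $(r,z)$. For $s\ge17$ it is the same in both arms. We denote the momenta dual to $(s,x,y,q)$ by $(\omega,\xi,\eta,p)$.

*Proof of Theorem 1.1 i).* Write a geodesic as $(z(t),X'(t))$. Since
$$\ddot z=\tfrac12\,\partial_zg_z(\dot X',\dot X')\ge0,$$
the function $z(t)$ is convex. If the geodesic is bounded, then $z$ is constant, $|z|<1/2$, and each term in (3.2) vanishes along it.

Thus $X'(t)\in\mathcal N$. A nonnegative function has zero differential at its zeros, so $d_{X'}\psi=0$ along the curve. Hence $X'$ is a $G$-geodesic, and $\dot s\ne0$. Reversing time if necessary, assume $\dot s>0$.

The momenta $\xi,\eta$ are conserved within each arm. On passing to the next arm they become $\xi/4$ and $4\eta$. Since they are bounded in both time directions, they vanish. The successive values of $(x,y)$ then form a complete orbit of the horseshoe, so they lie in $\mathcal C^2$.

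Finally, (3.2) gives $q=0$ on the time intervals where $b>0$. The geodesic is therefore a flow line of $K_0\times\{0\}$. Conversely, (3.3) shows that each such flow line is a geodesic. ∎

### 3.3. The return map.

Let $K^\pm$ be the part of $K_g$ on which $\pm\dot s>0$. Let $\Sigma$ be the set of unit covectors over $s=0$ near $K^+$, with coordinates $(x,y,\xi,\eta,q,p)$. Then
$$K_\Sigma:=K^+\cap\Sigma=\mathcal C^2\times\{0\}.$$
Let $\kappa$ be the return map, which is defined near $K_\Sigma$. By translation invariance, it acts by
$$(\xi,\eta)\mapsto(\xi/4,4\eta),\qquad(x,y)\mapsto f_\pm(x,y)+O(|\xi|+|\eta|).\tag{3.4}$$

When $\xi=\eta=0$, it acts on $(q,p)$ by a map $\kappa_0$ independent of $(x,y)$. This map is the same for both arms. Indeed, the $-$ arm is obtained from the $+$ arm by inserting a piece of length $2\pi$ with $k=1$, and deleting a piece of length $2\pi$ with $k=2$. Both pieces preserve $w$ and its momentum, and take the same time to cross.

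The origin is the only complete orbit of $\kappa_0$ in a small ball. Any other, combined with the fixed point $(x,y)=(1,1)$, would give an additional bounded geodesic.

## 4. ABSENCE OF RESONANCES

We now prove Theorem 1.1 ii). Suppose that (1.2) fails. Resonances are symmetric under $\lambda\mapsto-\bar\lambda$, so there is a sequence of them satisfying (2.2). Let $u$ and $W$ be as in Lemma 2.4. We will show that $W$ misses $K_g$, beginning with $K^+$.

### 4.1. Transfer operators.

We use three model Laplacians on $\mathbb R^n$. The operators $P_\pm$ come from (3.3) for $s\le21$, continued independently of $s$ for $s\ge21$. The operator $P_*$ comes from (3.3) for $s\ge17$, continued independently of $s$ for $s\le17$. In their coefficients we replace each component of $q$ by a small bounded function equal to that component near zero. This preserves all translation invariances. Let $E_\pm,E_*$ be the corresponding operators (2.3), with $T=30$.

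Call a model geodesic *axial* if, for $|s|\le100$, it has $\dot s>9/10$ and stays where $q$ has not been modified. A unit covector with $|s|\le31$, $\omega>0$, and $(\xi,\eta,q,p)$ small lies on an axial geodesic.

Let $\vartheta(s)$ pass from $0$ to $1$ on $[-\delta,\delta]$, where $\delta\le1/4$ will be chosen later. Put $\vartheta_c=\vartheta(\cdot-c)$. Let $\beta_c(s)$ be a cutoff supported in $|s-c|<1/2$ and equal to one near $|s-c|\le1/4$.

Lemma 2.3 and Proposition 2.2 give the following.

**Lemma 4.1.** *Let $v$ be moderate, and let $\gamma$ be the part $-1\le s\le21$ of an axial geodesic for $P_\pm$. Then $(P_\pm-\lambda^2)E_\pm\beta_0v=\beta_0v$ along $\gamma$, and $E_\pm\beta_0v=0$ along the part $s<-1/2$. These properties determine $E_\pm\beta_0v$ along $\gamma$. Over $s>1/2$, its wave front set consists of unit covectors.*

*The corresponding statements hold for $E_*\beta_{20}v$ on $19\le s\le31$.*

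In particular, suppose that $u$ solves the homogeneous equation along $\gamma$ and that $\beta_0v=[P_\pm,\vartheta]u$ along $\gamma$. Then
$$E_\pm\beta_0v=\vartheta u\quad\text{along }\gamma,\tag{4.1}$$
and similarly for $E_*$.

Let $a'(s,w,\omega,p)$ be a cutoff equal to one near
$$\{|s-20|\le1/4,\ w=0,\ \omega=1,\ p=0\},$$
with support in a small neighborhood of this set. Define
$$A_\pm=\operatorname{Op}(a')[P_\pm,\vartheta_{20}]E_\pm\beta_0,\qquad Z=[P_*,\vartheta_{30}]E_*\beta_{20}.$$
These operators commute with translations in $(x,y)$. Under the Fourier transform in $(x,y)$, with dual variable $\theta\in\mathbb R^2$, they become families $A_\pm(\theta)$, $Z(\theta)$ of operators on $L^2(ds\,dq)$.

**Proposition 4.2.** *With $\Lambda=Ce^{31\nu}$, we have*
$$\|A_\pm(\theta)\|,\ \|Z(\theta)\|\le\Lambda,\qquad\|A_\pm(\theta)-A_\pm(0)\|\le\Lambda|\theta|^2.\tag{4.2}$$
*Moreover, $A_+(0)+A_-(0)$ is negligible.*

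*Proof.* The commutators are first order operators involving only $\partial_s$, so the first bounds follow from the energy estimate. The difference $P_\pm(\theta)-P_\pm(0)$ is multiplication by a nonnegative function of size $O(|\theta|^2)$. Duhamel's formula gives
$$S_\theta(t)-S_0(t)=-\int_0^tS_0(t-t')\big(P_\pm(\theta)-P_\pm(0)\big)S_\theta(t')\,dt'.$$
Since $\|S_\theta(t')\|\le Ct'$, this proves the rest of (4.2).

For the last assertion, take the Fourier transform in $(r,z)$ as well, with dual variable $\zeta$. Only small $h\zeta$ contribute. By choosing almost maximizing data and passing to a subsequence, it suffices to treat $e^{i\zeta\cdot(r,z)}v(s,w)$, where $\|v\|=1$ and $h\zeta$ converges.

Write
$$E_\pm\beta_0\big(e^{i\zeta\cdot(r,z)}v\big)=e^{i\zeta\cdot(r,z)}u_\pm(s,w),\qquad\mu=(\lambda^2-|\zeta|^2)^{1/2}.$$
Then $\mu$ satisfies (2.1). Let $P_\pm^0$ be the restriction of $P_\pm$ to functions of $(s,w)$. Where $k_\pm$ is constant and $w$ is small, this is the operator $P^{(k)}$ of Lemma 2.5. Also $P_-^0=\mathcal TP_+^0\mathcal T^{-1}$.

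The two commutators with $\vartheta_{20}$ coincide. It is therefore enough to show that $u_++u_-=0$ at each point $m$ of the support of $a'$ in the given fiber. By Lemma 4.1 we may assume $|m|=\mu_0$.

Let $\gamma_+$ be the geodesic of $P_+^0$ through $m$. Its translate $\gamma_-$ by $2\pi$ in $s$ is a geodesic of $P_-^0$. By periodicity on the spherical pieces, $\gamma_-$ coincides with $\gamma_+$ for $s\le9$ and for $s\ge17$. The two equations agree for $s\le9$, so Lemma 4.1 gives $u_+=u_-$ along this part of the geodesic.

At the point with $s=8$, Lemma 2.5 with $k=1$ now gives
$$u_-=u_+=-e^{2\pi i\mu}\mathcal Tu_+.$$
Both $u_-$ and $\mathcal Tu_+$ are annihilated by $P_-^0-\mu^2$ along $\gamma_-$ for $8\le s\le21$. Hence
$$u_-=-e^{2\pi i\mu}\mathcal Tu_+\quad\text{at }m.$$
On the other hand, Lemma 2.5 with $k=2$ gives
$$u_+=e^{2\pi i\mu}\mathcal Tu_+\quad\text{at }m.$$
Adding these identities completes the proof. ∎

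### 4.2. Choice of cutoffs.

Let $\mathcal U\subset\Sigma$ be the set where $\operatorname{dist}((x,y),\mathcal C^2)$, $|\xi|$, $|\eta|$ and $|(q,p)|$ are all less than $\varepsilon_0$. We take $\varepsilon_0$ so small that every geodesic through $\overline{\mathcal U}$ has the following properties, for one circuit in either direction:

- It stays where (3.3) holds.
- It is axial for the models.
- It crosses $|s-20|\le1/4$ in the interior of $\{a'=1\}$.

There is a smaller neighborhood $\mathcal U'$ of $K_\Sigma$ such that
$$m\in W\cap\mathcal U'\quad\Longrightarrow\quad\kappa^{-j}m\in\mathcal U\quad\text{for all }j\ge0.\tag{4.3}$$
Otherwise there are points $m_i\in W$ tending to $K_\Sigma$ whose backward orbits first leave $\mathcal U$ after $j_i\to\infty$ steps. A limit of the points $\kappa^{-j_i}m_i$ lies in $W\setminus\mathcal U$. Its geodesic is bounded in the future by construction, and in the past by Lemma 2.4. So it lies in $K_\Sigma$, a contradiction.

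**Lemma 4.3.** *There are $\delta,t>0$, a cutoff $\rho$ on $\mathbb R$, and a cutoff $a(s,q,\omega,\xi,\eta,p)$ with the following properties. Put $\chi=\rho(x)\rho(y)a$.*

*i) The function $\rho$ is one on the $t/2$-neighborhood of $\mathcal C$, and is supported in its $t$-neighborhood. Also $\chi=1$ near $K^+\cap\{|s|\le\delta\}$.*

*ii) Unit covectors in $\operatorname{supp}\chi\cap\{|s|\le\delta\}$ lie on geodesics through $\mathcal U'$. On $\operatorname{supp}a$, the momenta $\xi,\eta$ are so small that $(x,y)$ drifts by less than $t/100$ along the preceding model circuit.*

*iii) If $m\in W\cap\operatorname{supp}\chi$ and $|s(m)|\le\delta$, then one circuit earlier its geodesic crosses $|s|\le\delta$ in the interior of $\{\chi=1\}$.*

*Proof.* Let $W_0$ be the compact set of $(q,p)$ whose backward $\kappa_0$-orbit stays in the closed ball of radius $\varepsilon_0$. By Section 3.3, the sets $\kappa_0^{-j}W_0$ decrease to $\{0\}$. The function
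$$H(e)=\sup_{j\ge0}\,(2-2^{-j})|\kappa_0^{-j}e|$$
is therefore continuous on $W_0$. It satisfies $H(e)\ge|e|$, and $H(\kappa_0^{-1}e)<H(e)$ for $e\ne0$.

For small $t$, choose $\chi_2(q,p)$ equal to one near $\kappa_0^{-1}\{H\le t\}$, and supported in $\{|e|<2t\}\setminus\{H\ge t\}$. Then
$$\chi_2=1\quad\text{near }\kappa_0^{-1}(W_0\cap\operatorname{supp}\chi_2)\text{ and near }0.\tag{4.4}$$

Choose $\rho$ as in i), with $0\le\rho\le1$, and put
$$a=\beta_0(s)\chi_0(\omega)\chi_1(\xi/\varepsilon)\chi_1(\eta/\varepsilon)\chi_2(q,p).$$
Here $\chi_0\in\mathcal G$ is compactly supported in $(0,\infty)$ and equals one on $[1/2,2]$. The function $\chi_1$ equals one on $[-1,1]$ and is supported in $[-2,2]$. Taking $t$, then $\varepsilon$, then $\delta$ small gives i) and ii).

For iii), first let $s(m)=0$. By (4.3) and (3.4), we have $\xi(m)=0$. Since $\kappa^{-1}$ divides $\eta$ by four, both $\chi_1$ factors equal one near $\kappa^{-1}m$.

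If also $\eta(m)=0$, then (4.3) gives $y(m)\in\mathcal C$ and $(q,p)(m)\in W_0$. At $\kappa^{-1}m$, therefore, $x\in c_\pm(\operatorname{supp}\rho)$ and $y\in\mathcal C$, and (4.4) applies. All the remaining factors of $\chi$ equal one near that point.

These are open conditions and $W$ is closed. By compactness they persist for $|\eta(m)|\le2\varepsilon$ when $\varepsilon$ is small. They then persist throughout the two slabs when $\delta$ is small. ∎

### 4.3. Proof of Theorem 1.1 ii).

The change of coordinates at the end of an arm is the unitary operator
$$F_\pm v(s,x,y,q)=v\big(s+L,f_\pm^{-1}(x,y),q\big).$$
Define
$$\mathcal M=\operatorname{Op}(a)\sum_\pm F_\pm ZA_\pm.$$
Let $u_0=[-\Delta_g,\vartheta]u$ near $s=0$. We regard it as a compactly supported function on $\mathbb R^n$, after multiplication by a cutoff in $(x,y,q)$ equal to one on a neighborhood of the relevant geodesic segments. Set
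$$v=\rho(x)\operatorname{Op}(a)\rho(y)u_0.$$
Below, $\rho$ without an argument means multiplication by $\rho(x)$.

**Lemma 4.4.** *The sequence $v-\rho\mathcal Mv$ is negligible in $L^2(\mathbb R^n)$, and the operator $\rho\mathcal M(1-\rho)$ is negligible.*

*Proof.* Put $v_\pm=F_\pm ZA_\pm v$. We claim that
$$v_++v_-=\rho(y)u_0\quad\text{at every }m\in\operatorname{supp}(\rho(x)a).\tag{4.5}$$
By Lemma 4.1, only unit covectors with $|s|\le\delta$ need be considered. For such $m$, the behavior of $v_\pm$ is determined by $v$ along the preceding model circuit through the arm $\pm$.

If that circuit meets $\operatorname{WF}(v)$, it starts with $y\in\operatorname{supp}\rho$. By Lemma 4.3 i) and ii),
$$y(m)\in c_\pm(I)\cap\operatorname{int}\{\rho=1\}.\tag{4.6}$$
This proves (4.5) when $y(m)\notin\operatorname{supp}\rho$.

Now suppose $y(m)\in\operatorname{supp}\rho$, say $y(m)\in c_+(I)$. Then $v_-=0$ at $m$, and the model circuit through the $+$ arm is a geodesic of $g$. If $m\notin W$, this geodesic misses $W\supset\operatorname{WF}(v)$, so both sides of (4.5) vanish at $m$.

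If $m\in W$, Lemma 4.3 iii) gives $v=u_0$ along the initial part of the circuit. Applying (4.1) twice, first for $E_+$ and then for $E_*$, we find $v_+=u_0$ at $m$. Since (4.6) holds in this case, (4.5) follows.

The sequences in (4.5) are negligible for large $|y|$, and $\rho(x)a$ has compact support in all the other variables. Applying $\rho\operatorname{Op}(a)$ proves the first assertion.

For the second, note that up to a negligible operator, the output of $\mathcal M$ at $y$ depends only on the input within a bounded distance of $4y$. Translating the input in $y$ translates the output by a quarter as much. By almost orthogonality, it suffices to consider bounded sequences of inputs supported in $|y|\le1$.

A model circuit ending in $\operatorname{supp}(\rho(x)a)$ starts within $t/100$ of $c_\pm(\operatorname{supp}\rho)$ in the $x$ variable. It thus starts in the interior of $\{\rho=1\}$. By Lemma 4.1, every such sequence has negligible image under $\rho\mathcal M(1-\rho)$. Choosing almost maximizing inputs gives the operator bound. ∎

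The next lemma turns the cancellation at $\theta=0$ into decay. Choose $\alpha'>\alpha$ with $2\alpha'<1/\sigma$, and put $N=\lceil h^{-\alpha'}\rceil$.

**Lemma 4.5.** *For small $h$, we have $\|\mathcal M\|\le\Lambda_1$ with $\log\Lambda_1=O(h^{-\alpha})$, and*
$$\|\mathcal M^N\|\le e^{-cN^2}.$$

*Proof.* Let $D=\operatorname{diag}(4,1/4)$ and $e_\pm=\pm(3/4,-3)$, so that $f_\pm^{-1}(x,y)=D^{-1}(x,y)+e_\pm$. After the Fourier transform in $(x,y)$,
$$\widehat{\mathcal Mv}(\theta)=B(\theta)\hat v(D\theta).$$
Here $B(\theta)$ is the operator
$$Z(D\theta)\sum_\pm e^{ie_\pm\cdot D\theta}A_\pm(D\theta),$$
followed by a translation in $s$ and the fiber of $\operatorname{Op}(a)$. In particular, $B(\theta)=0$ unless $|\theta_1|,|\theta_2|\le h^{-1}$. By Proposition 4.2, with $\Lambda_1=C\Lambda^2$,
$$\|B(\theta)\|\le\Lambda_1\min\left(1,\ |\theta|+e^{-ch^{-1/\sigma}}\right).\tag{4.7}$$

Since $\det D=1$,
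$$\|\mathcal M^N\|\le\sup_\theta\prod_{j=0}^{N-1}\|B(D^j\theta)\|.$$
The product vanishes unless $|\theta_2|\le h^{-1}$ and $4^{N-1}|\theta_1|\le h^{-1}$. In that case,
$$|D^j\theta|\le h^{-1}\big(4^{j-N+1}+4^{-j}\big)\le8h^{-1}4^{-N/3}\qquad\text{for }N/3\le j\le2N/3.$$
For these $j$, (4.7) gives $\|B(D^j\theta)\|\le\Lambda_1e^{-c'N}$. Hence
$$\|\mathcal M^N\|\le\Lambda_1^Ne^{-c'N^2/4}.$$
As $\log\Lambda_1=o(N)$, the lemma follows. ∎

*Proof of Theorem 1.1 ii).* Iterating the two assertions of Lemma 4.4 gives
$$v=\rho\mathcal M^Nv+O\left(N\Lambda_1^Ne^{-ch^{-1/\sigma}}(1+\|v\|)\right).$$
The error is negligible, because $v$ is moderate and
$$N\log\Lambda_1=O(h^{-\alpha-\alpha'})=o(h^{-1/\sigma}).$$
By Lemma 4.5, we can absorb $\rho\mathcal M^Nv$ into the left side. Thus $v$ is negligible.

Since $\chi=1$ near $K^+\cap\{|s|\le\delta\}$, it follows that $(-\Delta_g-\lambda^2)(\vartheta u)=0$ along each geodesic of $K^+$ as it crosses this slab. But $\vartheta u$ vanishes for $s<-\delta$. Proposition 2.2 shows that the geodesic misses $W$. Hence $W\cap K^+=\emptyset$.

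For $K^-$ we reverse $s$ and exchange the roles of $x$ and $y$. A circuit now consists of the change of coordinates $F_\pm^{-1}$, then the common part of the arms, and then the part where they differ. With passage operators defined in the reverse direction, $F_\pm ZA_\pm$ is replaced by $A_\pm ZF_\pm^{-1}$.

Lemma 2.5 is invariant under $s\mapsto-s$. So the proof of Proposition 4.2, using first $k=2$ and then $k=1$, again shows that $A_+(0)+A_-(0)$ is negligible. The remaining steps are unchanged, and give $W\cap K^-=\emptyset$.

This contradicts Lemma 2.4. Since $g$ belongs to every $\mathcal G^\sigma$, the argument applies to the same metric for every $\alpha<1/2$. ∎

**Remark 1.** The exactness of the cancellation is essential to this proof. If $A_+(0)+A_-(0)$ were only $O(h^J)$ for a fixed $J$, the same argument would exclude resonances from just one logarithmic region. The factor $\varphi^4$ in (3.1) is what makes the cancellation exact. It supplies the term $k^2/4$, without which the two spherical pieces would differ in phase at order $h$.

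## 5. THE WAVE TRACE

We conclude by deducing Theorems 1.2 and 1.3. The distribution $\Theta_g$ is defined by integrating the difference of the two wave kernels over the diagonal, each with its own volume form. For bounded $t$, this difference has compact support.

*Proof of Theorem 1.2.* In odd dimensions, the Poisson formula for resonances [22] states that
$$2\Theta_g(t)=\sum_{\lambda\in\mathcal R_g}e^{-i\lambda|t|}\quad\text{in }\mathcal D'(\mathbb R\setminus\{0\}).$$
The number of resonances with $|\lambda|\le R$ is $O(R^n)$ [10, Section 4.3]. By (1.2), all but finitely many terms are bounded by $\exp(-|t||\lambda|^{1/4})$. The series and all its derivatives therefore converge locally uniformly for $t\ne0$. ∎

*Proof of Theorem 1.3.* Place the non-Euclidean part of $g$ in the flat torus $\mathbb R^n/R\mathbb Z^n$, with $R$ large. The resulting metric $g_R$ retains all the closed geodesics of $g$.

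For $|t|<NL+1$, the wave kernel on the diagonal at a point depends only on the metric within distance $NL+1$ of that point. For large $R$, it follows that on this time interval
$$\operatorname{tr}\cos t\sqrt{-\Delta_{g_R}}=\operatorname{tr}\cos t\sqrt{-\Delta_{\rm flat}}+\Theta_g(t).$$
The first term on the right is smooth for $0<|t|<R$, by the Poisson relation for the flat torus. The second is smooth for $t\ne0$, by Theorem 1.2. ∎
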